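\documentclass{amsart}
\usepackage{amssymb,parskip}
\usepackage[colorlinks]{hyperref}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\hq}{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Volume and characteristic classes]{Volume and characteristic classes in the cohomology of measure preserving homeomorphism groups}
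\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact oriented manifold and $\omega$ the measure of a volume form. We construct homology classes of the discrete group of $\omega$-preserving homeomorphisms of $M$, and obtain the following.
\begin{itemize}
\item If $M$ is closed and aspherical, $\dim M\geq3$ and $\pi_1(M)$ has trivial center, then the ordinary cohomology of $M$ embeds in that of $\Homeo_0(M,\omega)$. In particular, the volume class is non-zero.
\item If $M$ has non-empty boundary and $\dim M\geq 2$, then every non-zero rational characteristic class of topological $M$-bundles, trivialized along the boundary, is non-zero on some flat bundle with $\omega$-preserving holonomy.
\end{itemize}
Both statements are false for diffeomorphisms. The proofs rest on a Mather--Thurston theorem for measure preserving homeomorphisms.
\end{abstract}

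\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented smooth $n$-manifold, and let $\omega$ be the measure of a volume form. Write $\pi_M$ for the quotient of $\pi_1(M)$ by its center. By averaging cocycles over trajectories, Brandenbursky and Marcinkowski \cite{BM22} obtained a homomorphism
$$\Gamma\colon \HH^\bullet(\pi_M)\to \HH^\bullet(\Homeo_0(M,\omega)),$$
together with a version $\Gamma_b$ in bounded cohomology. Unless stated otherwise, coefficients are real and transformation groups are discrete.

Much is known about $\Gamma_b$, see \cite{BM22,BM23,Nit,Bra}. It is shown in \cite{BM23} that the image of the bounded volume class has positive norm for hyperbolic surfaces and some hyperbolic $3$-manifolds. That proof detects classes on free subgroups, so it gives no information on ordinary cohomology above degree one. Nitsche \cite{Nit} found ordinary classes in dimension at least five under the assumption that $\pi_1(M)$ retracts onto $\Z^2$ by a map killing the center.

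This paper is about ordinary cohomology. Two local identities kill many classes on groups of volume preserving diffeomorphisms: the transverse volume form has square zero, and the Bott vanishing theorem holds. We show that the two families of classes described below survive on groups of homeomorphisms.

\textbf{The volume class.} Suppose that $M$ is aspherical and $\pi_1(M)$ has trivial center. Then $[\omega]\in\HH^n(M)=\HH^n(\pi_M)$, and $\Gamma([\omega])$ is called the volume class. The problem of its non-triviality was raised, in bounded and in ordinary cohomology, in the last section of \cite{BM22}.

The strongest earlier result is due to Nosaka \cite{Nos}, who builds on work of McDuff \cite{McD82,McD83} on diffeomorphisms. For $n\geq3$ he proves that the volume class is non-zero if the rational Pontryagin classes of $M$ vanish and $M$ is not an even dimensional rational homology sphere. He also shows that smooth methods stop there. The class vanishes on $\Diff_0(M,\omega)$ for even dimensional rational homology spheres, and for non-positively curved manifolds with a non-zero rational Pontryagin class. Our first theorem needs neither hypothesis and covers every degree.

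\begin{theorem}\label{t:gamma}
Let $n\geq3$. If $c\in\HH^k(\pi_M)$ has non-zero image in $\HH^k(M)$, then $\Gamma(c)\neq0$. In particular, if $M$ is aspherical and $\pi_1(M)$ has trivial center, then
$$\Gamma\colon\HH^\bullet(M)\to\HH^\bullet(\Homeo_0(M,\omega))$$
is injective.
\end{theorem}

A bounded class which pairs non-trivially with a cycle has positive norm. Hence the bounded volume class has positive norm, and is not exact, for every closed oriented negatively curved manifold of dimension at least three. For complex hyperbolic manifolds of complex dimension at least two we obtain a non-zero class on $\Homeo_0(M,\omega)$ whose restriction to $\Diff_0(M,\omega)$ is zero by \cite{Nos}.

Theorem \ref{t:gamma} follows from a statement that does not involve the fundamental group. Let $\overline B\Homeo_0(M,\omega)$ be the homotopy fiber of the map from $B\Homeo_0(M,\omega)$ to the classifying space of the topological group $\Homeo_0(M)$. Averaging the leaves of a foliated product defines the homomorphism $\av$ below. In degree one it is the mass flow, whose surjectivity is a theorem of Fathi \cite{Fat}.

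\begin{theorem}\label{t:flow}
Let $n\geq3$. For every $k$ the map
$$\av\colon \HH_k(\overline B\Homeo_0(M,\omega))\to\HH_k(M)$$
is onto.
\end{theorem}

\textbf{Characteristic classes.} By a theorem of Thurston \cite{Thu,McD80}, every topological bundle with compact manifold fiber is homologous to a flat one. We show that, for fibers with boundary, the flat bundle can be chosen to preserve a given volume. Let $\Homeo_c(W,\omega)$ consist of the $\omega$-preserving homeomorphisms of $W$ which are the identity near $\partial W$.

\begin{theorem}\label{t:char}
Let $W$ be a compact connected oriented smooth manifold of dimension at least two, with $\partial W\neq\emptyset$. Let $\omega$ be the measure of a volume form on $W$. Then
$$\HH_\bullet(\Homeo_c(W,\omega);\Z)\to \HH_\bullet(B\Homeo(W,\partial W)^{\rm top};\Z)$$
is onto.
\end{theorem}

\begin{corollary}\label{c:mmm}
Let $S$ be a closed oriented surface of genus $g$. The Miller--Morita--Mumford classes define a homomorphism
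$$\Q[\kappa_1,\kappa_2,\ldots]\to\HH^\bullet(\Homeo_+(S,\omega);\Q)$$
which is injective in any given degree once $g$ is large enough.
\end{corollary}

On area preserving diffeomorphisms the powers of $\kappa_1$ are stably non-zero \cite{KM}, while $\kappa_i=0$ for $i\geq3$ by Bott vanishing \cite{Mor}.

\textbf{The method and the plan of the paper.} Section \ref{s:prelim} contains definitions and the results we quote. In Section \ref{s:MT} we compare measure preserving homeomorphisms of an open manifold with sections of a fibration. Its fiber $X$ classifies framed measured Haefliger structures. The smooth counterpart is McDuff's theorem \cite{McD82}, and the use of homology fibrations goes back to Segal and McDuff \cite{Seg,McD80}.

The next two sections prove facts about $X$ that fail in the smooth category. In Section \ref{s:repeat} we adapt the infinite repetition of Mather \cite{Mat}, halving the mass at each step as in \cite{Fat}. This removes the Bott obstruction. Combined with an infinite twist, it also kills the Whitehead products responsible for the square zero identity. In Section \ref{s:mass} we place a unit mass on an arc and let it travel through the manifold, using a theorem of Tsuboi. The theorems are proved in Section \ref{s:proof}. Section \ref{s:products} treats products of classes.

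\section{Preliminaries}\label{s:prelim}

Throughout, $n\geq2$, manifolds are oriented, and embeddings and homeomorphisms preserve orientation. We write $Y\hq G$ for a homotopy quotient. A homology equivalence is a map inducing an isomorphism in integral homology.

\subsection{Good measures.}
A Radon measure on a manifold is \textbf{good} if it has no atoms, is positive on non-empty open sets, and vanishes on the boundary. It need not be absolutely continuous. We always cut manifolds along hypersurfaces of measure zero. This is possible because only countably many levels of a collar have positive measure.

Let $H$ be the group of compactly supported homeomorphisms of $\R^n$ preserving Lebesgue measure. We use the following results.

\begin{itemize}
\item[(OU)] Two good measures of equal mass on a compact connected manifold differ by a homeomorphism isotopic to the identity relative to the boundary \cite{OU,Fat}.
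\item[(F1)] For closed $M$, the inclusion $\Homeo(M,\omega)\to\Homeo(M)$ of topological groups is a weak equivalence \cite{Fat}.
\item[(F2)] For $n\geq3$ the group of compactly supported measure preserving homeomorphisms of an open $n$-ball is perfect \cite{Fat}. Hence so is $H$.
\item[(EK)] An embedding of a neighborhood of a compact set $C$, close enough to the inclusion, agrees near $C$ with a compactly supported homeomorphism. The latter depends continuously on the embedding. It can be taken to be the identity near a closed set if the embeddings are the identity on a fixed neighborhood of that set \cite{EK}.
\end{itemize}

If good measures $m,\mu$ on a connected open manifold $N$ agree outside a compact set, we call $(m-\mu)(N)$ the \textbf{excess} of $m$. By (OU), the excess is zero exactly when $m$ and $\mu$ differ by a compactly supported isotopy.

\subsection{Measured foliations and scanning.}
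Let $\G$ be the \'etale groupoid of germs of homeomorphisms of $\R^n$ preserving Lebesgue measure. Let $N$ be an $n$-manifold. A \textbf{family on $N$ over $Y$} is a foliation of $Y\times N$ defined by local maps to $\R^n$ which are open embeddings on the slices $\{y\}\times N$, and whose transition maps lie in $\G$. By (OU), a family over a point is the same as a good measure. Families over simplices form a Kan complex $\Psi(N)$.

Fix a good measure $\mu$ on a connected $N$. A family is \textbf{supported in $C$} if outside $Y\times C$ it is the constant family $\mu$. Compactly supported families form a subcomplex $\Psi_c(N)=\Psi_c(N,\mu)$.

Let $\cH$ be the topological group of compactly supported homeomorphisms of $N$. Each of its singular simplices is required to have a common compact support. Let $\mathcal M$ be the set of good measures equal to $\mu$ outside a compact set. A compactly supported family over a simplex is a product, so
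\begin{equation}\label{e:quot}
\Psi_c(N)=(\Sing\cH\times\mathcal M)/\cH^\delta ,
\end{equation}
where the discrete group $\cH^\delta$ acts freely. The components of $\Psi_c(N)$ are therefore distinguished by the excess. For $N=\R^n$ the group $\cH$ is weakly contractible, and the component of Lebesgue measure is $BH$. For closed $M$, the component of $\omega$ in $\Psi(M)$ is $\overline B\Homeo_0(M,\omega)$ by (F1). Multiplying measures by a constant identifies all components of $\Psi(M)$.

Let $X$ be the homotopy fiber of the normal bundle map
$$B\G\to B\mathrm{STop}(n).$$
For an oriented $\R^n$-bundle $\xi$ over $Y$, let $X_\xi\to Y$ be the induced fibration. Haefliger's graph construction \cite{Hae} identifies $X$ with $\Psi(\R^n)$ and $B\G$ with $\Psi(\R^n)\hq\mathrm{STop}(n)$.

The measure $\mu$ determines a section $s_\mu$ of $X_{TN}$. Let $\cS(N)$ be the space of sections equal to $s_\mu$ outside a compact set. Taking germs gives the \textbf{scanning map}
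$$\Psi_c(N)\to\cS(N).$$
It is $\cH$-equivariant and natural for measure preserving open embeddings.

The sheaf $\Psi$ is microflexible. Indeed, for a short time a deformation of a family near a compact set is the pull-back of its initial value by embeddings close to the inclusion, and these extend by (EK). Thus Gromov's theorem applies, see \cite{Gro} and, for topological manifolds, \cite[Theorem 1.1]{Kup}. We state it together with three other results from topology.

\begin{itemize}
\item[(G)] On a manifold without compact components, with any prescribed germ along the boundary, scanning is a weak equivalence.
\item[(MS)] Suppose all maps in a diagram of spaces are homology equivalences. Then each space maps by a homology equivalence to the corresponding homotopy fiber of the projection from the homotopy colimit to the nerve \cite{MS}.
\item[(M)] For a fibration with simply connected fiber over a finite relative complex, fiberwise rationalization rationalizes each component of the space of sections \cite{Mol}.
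\item[(T)] For a closed smooth manifold $F$, the homotopy fiber of the map $B\Diff^1_+(F)^\delta\to B\Diff^1_+(F)^{\rm top}$ is acyclic \cite{Tsu}.
\end{itemize}

\subsection{Mass flow and the transverse class.}
Let $\mathcal A^\bullet$ be the sheaves of locally bounded Borel Alexander--Spanier cochains on a manifold. They form a fine resolution of $\R$, natural under homeomorphisms.

The leaves of a family on $M$ over $\Delta^k$ are graphs of singular simplices $\ell_x$, indexed by the points $x$ of one slice. After subdivision we can evaluate a cochain on $\ell_x$ and integrate over $x$ with respect to the transverse measure. This defines
$$\av\colon\HH_k(\Psi(M))\to\HH_k(M).$$

Choose a relatively compact Borel fundamental domain in the $\pi_M$-cover of $M$. For $f\in\Homeo_0(M,\omega)$, lift the trajectory from $x$ to $f(x)$ starting in this domain. Let $\gamma(f,x)\in\pi_M$ label the translate in which the lift ends. By definition,
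$$\Gamma(c)(f_0,\ldots,f_k)=\int_M c(\gamma(f_0,x),\ldots,\gamma(f_k,x))\,d\omega(x).$$
The pull-back $c_M$ of $c$ to $M$ is computed by lifting a simplex and applying $c$ to the labels of its vertices. Every class in the component of $\omega$ is represented by simplices with all vertices equal to $\omega$. If such a simplex has holonomies $f_0,\ldots,f_k$, then $c_M(\ell_x)$ is the integrand above. Hence, for the projection $p\colon\overline B\Homeo_0(M,\omega)\to B\Homeo_0(M,\omega)$,
\begin{equation}\label{e:gamma}
\langle\Gamma(c),p_*z\rangle=\langle c_M,\av(z)\rangle .
\end{equation}

We also need the class dual to the Ruelle--Sullivan cycle. The duals of the complexes of compactly supported sections of $\mathcal A^\bullet$ form a complex of $\G$-sheaves on $\R^n$. By Poincar\'e duality it resolves $\R[n]$. Lebesgue integration on $\mathcal A^0$ is an invariant cocycle of this complex. Since sheaf cohomology of $\G$ with constant coefficients is the cohomology of $B\G$ \cite{Moe}, we obtain the \textbf{transverse class} $\Theta\in\HH^n(B\G)$.

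Let $\ev\colon\cS(M)\times M\to B\G$ be the evaluation map. For $z\in\HH_k(\Psi(M))$ and $c\in\HH^k(M)$,
\begin{equation}\label{e:RS}
\langle c,\av(z)\rangle=\pm\langle c\cup\ev^*\Theta,\,z\times[M]\rangle .
\end{equation}
To see this, compute the cohomology of a flat $M$-bundle as that of its base with coefficients in $\mathcal A^\bullet(M)$, or, with a shift by $n$, in the dual complex. The pairing of these two complexes induces the cup product followed by fiber integration. The class $\Theta$ is the invariant functional on $\mathcal A^0(M)$ given by the measure. Pairing with it restricts $c$ to the leaves and integrates. We fix the sign of $\Theta$ so that $\langle s_m^*\Theta,[M]\rangle=m(M)$.

\section{Comparison with a space of sections}\label{s:MT}

\begin{theorem}\label{t:MT}
Let $N$ be the interior of a compact connected smooth $n$-manifold, and let $\mu$ be a good measure with $\mu(N)=\infty$. Then $\Psi_c(N)\to\cS(N)$ is a homology equivalence.
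\end{theorem}

Fix an end of infinite measure. Let $R$ be the intersection of $N$ with a small closed half-ball centered on the corresponding boundary component. Thus $R\cong\R^{n-1}\times[0,\infty)$ is closed in $N$, with frontier $Q\cong\R^{n-1}$. We choose $R$ so that the corresponding end of $N\setminus R$ still has infinite measure. One of any two disjoint half-balls has this property.

\begin{lemma}\label{l:push}
For every $\nu\in\mathcal M$, the inclusion $\Psi_c(N\setminus R,\nu)\to\Psi_c(N,\nu)$ is a homology equivalence.
\end{lemma}

\begin{proof}
Let $C'\subset N\setminus R$ and $C\subset N$ be compact. It suffices to find a $\nu$-preserving $h$ in the identity component of $\cH$ which fixes $C'$ pointwise and satisfies $h(C)\cap R=\emptyset$. Such an $h$ acts trivially on the homology of $\Psi_c(N)$ and moves cycles supported in $C$ off $R$, which gives surjectivity. It moves bounding chains off $R$ while fixing cycles supported in $C'$, which gives injectivity.

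We may assume that $C'\subset C$ are complements of open collars of the ends of $N\setminus R$ and of $N$. Let $O$ be the component of $N\setminus C'$ containing $R$. Pushing along the last coordinate of a slightly larger half-space gives $k$, compactly supported in $O$, with $k(C)\cap R=\emptyset$.

The manifold $O\setminus R$ is connected and has infinite measure. So it carries a good measure of excess zero which agrees with $k_*\nu$ on $k(C)\cap O$ and with $\nu$ outside a compact set. By (OU) we can modify $k$ inside $O\setminus R$ so that it preserves $\nu$ on $C$. Now $k_*\nu-\nu$ has total mass zero and is carried by the collar $O\setminus k(C)$. Applying (OU) to a compact part of the closed collar gives $h$.
\end{proof}

Let $E$ and $B$ be the spaces of germs of families along $\overline{N\setminus R}$ and along $Q$, equal to $\mu$ outside a compact set. Let $r\colon E\to B$ be the restriction. Suppose $b$ is a germ along $Q$ of a family over an open set $U\subset\R^d$, with support compact locally in $U$. Define $E_b$ to be the simplicial set of pairs $(t,\mathcal F)$, where $t\colon\Delta^k\to U$ is continuous, $\mathcal F\in E_k$ and $r\mathcal F=t^*b$.

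\begin{lemma}\label{l:fibration}
If $U=\R^d$, then $E_{b(u)}\to E_b$ is a homology equivalence for every $u\in U$.
\end{lemma}

\begin{proof}
We prove the same statement for all convex open subsets $U$ of a small neighborhood of an arbitrary point $u_0$. The lemma then follows from the Mayer--Vietoris spectral sequence of a cover of $\R^d$ by small convex sets.

Extend the germ $b(u_0)$ to a measure $\nu\in\mathcal M$. Near $u_0$, the family $b$ is the pull-back of $\nu$ by embeddings of a neighborhood of $Q$ which are close to the inclusion and equal to it outside a compact set. By (EK) their germs extend to a continuous family $h_u\in\cH$. Transport families by $h_u$ and extend them by $\nu$. This identifies $E_b$ with the set of pairs $(t,\mathcal F)$, with $\mathcal F$ in $F=\Psi_c(N,\nu)$, such that $\mathcal F$ is the constant family $\nu$ near $\{(s,x): x\in h_{t(s)}(R)\}$.

For compact $C\subset N$, let $F_C\subset F$ consist of the families supported in $C$. Let $U_C$ be the open set of $u\in U$ with $C\cap h_u(R)=\emptyset$. Consider the bisimplicial set
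$$Y_p=\coprod_{C_0\subset\cdots\subset C_p}\Sing(U_{C_p})\times F_{C_0}$$
and its augmentation to $E_b$. The preimage of a simplex is the nerve of a collection of compact sets closed under finite unions, so it is empty or contractible. It is non-empty for all simplices of a fine enough subdivision of any given simplex. By the usual small simplices argument, $Y\to E_b$ is a homology equivalence.

For open $V\subset U$, let $\Z_V$ be the constant sheaf on $V$ extended by zero. Poincar\'e duality identifies the singular chains of $V$, naturally in $V$, with the compactly supported cochains of $U$ with coefficients in $\Z_V$, shifted by $d$. Compactly supported cohomology of $U$ commutes with direct sums and vanishes above degree $d$. So the homology of $Y$ is the shifted compactly supported hypercohomology of the total complex of sheaves
$$\mathcal K=\bigoplus_{C_0\subset\cdots\subset C_p}\Z_{U_{C_p}}\otimes C_\bullet(F_{C_0}).$$
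The stalk of $\mathcal K$ at $u$ computes the homology of the directed union $\Psi_c(N\setminus h_u(R),\nu)$. By Lemma \ref{l:push}, applied to $h_u^*\nu$, the map from $\mathcal K$ to the constant complex $C_\bullet(F)$ is a quasi-isomorphism. Hence $E_b\to\Sing(U)\times F$ is a homology equivalence. The same lemma shows that $E_{b(u)}\to F$ is one. As $U$ is contractible, the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:MT}]
Consider the category of all $b$ as above with $U=\R^d$, $d\geq0$. Its morphisms are the continuous maps which pull one germ back to the other. For a $k$-simplex $\beta$ of $B$, the category of factorizations $\beta=t^*b$ is contractible. Indeed, if $\rho\colon\R^k\to\Delta^k$ is a retraction, then $t\rho$ is a natural morphism from the factorization through $\rho^*\beta$ to any other one.

It follows that $B$ is equivalent to the nerve of this category and $E$ to the homotopy colimit of the spaces $E_b$, compatibly with $r$. By Lemma \ref{l:fibration} and (MS), the fiber $E_\mu=\Psi_c(N\setminus R)$ maps to the homotopy fiber of $r$ by a homology equivalence.

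Exhaust $\overline{N\setminus R}$ by compact connected submanifolds meeting $Q$ in discs. No boundary condition is imposed in the interiors of these discs, so (G) applies after adding an open collar beyond them. Thus scanning identifies $E$ and $B$ with the corresponding spaces of sections, and the homotopy fiber of $r$ with $\cS(N\setminus R)$. Finally, $\cS(N\setminus R)\simeq\cS(N)$, because compactly supported sections over a half-space form a contractible space. Lemma \ref{l:push} finishes the proof.
\end{proof}

A framing of $N$ and a null-homotopy of $s_\mu\colon N\to X$ identify $\cS(N)$ with the space $\Map_*(N^+,X)$ of based maps on the one-point compactification. In particular, we have a homology equivalence $BH\to\Omega^n_0X$.

\begin{corollary}\label{c:X}
The space $X$ is $(n-1)$-connected, and $\Theta\colon\pi_n(X)\to\R$ is an isomorphism. If $n\geq3$, then $\pi_{n+1}(X)=0$.
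\end{corollary}

\begin{proof}
The space $X$ is connected, as $B\G$ is connected and $B\mathrm{STop}(n)$ is simply connected. By Theorem \ref{t:MT}, the excess identifies $\pi_n(X)=\pi_0\cS(\R^n)$ with $\R$. Evaluating $\Theta$ gives the same number.

For $0<i<n$, let $N\cong S^{n-i}\times\R^i$ be a standard tubular neighborhood in $\R^n$, stretched to have infinite measure. Then $N^+\simeq S^n\vee S^i$, and $\pi_0\cS(N)\to\pi_0\cS(\R^n)$ is the projection $\pi_n(X)\times\pi_i(X)\to\pi_n(X)$. It is bijective by Theorem \ref{t:MT}, so $\pi_i(X)=0$. Lastly, $\pi_{n+1}(X)=\HH_1(H;\Z)$, and we use (F2).
\end{proof}

We write $\iota_a\in\pi_n(X)$ for the class with $\Theta(\iota_a)=a$.

\section{Infinite repetition}\label{s:repeat}

\subsection{The repetition lemma.}
Call $K\subset\R^n$ \textbf{admissible} if it is a compact locally flat $n$-submanifold with null boundary and connected complement. Let $C$ be a convex open set.

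\begin{enumerate}
\item If $C$ has larger volume than $K$, then some $g\in H$ carries $K$ into $C$.
\item If $g\in H$ and $K\cup g(K)\subset C$, then $g|_K$ extends to an element of $H$ supported in $C$.
\end{enumerate}

For (2), conjugate $g$ by a homeomorphism $\R^n\to C$ fixing $K\cup g(K)$, and apply (OU) to the connected complement of $g(K)$ in $C$. For (1), first move $K$ into $C$ by any compactly supported homeomorphism. Extend the image measure from the image of $K$ to a good measure of excess zero on $C$, and straighten it by (OU). Then correct the measure on the complement as before.

With field coefficients, $\HH_\bullet(H)=\HH_\bullet(\Omega_0^nX)$ is a commutative Hopf algebra. By naturality of scanning, its product is induced by multiplying homeomorphisms supported in disjoint convex sets.

\begin{lemma}\label{l:swindle}
Let $K_0\supset K_1\supset\cdots$ be admissible sets with summable volumes. Let $P<H$, and let $\theta$ be an endomorphism of $P$ such that $\theta^i(P)$ is supported in $K_i$ for all $i\geq0$. Let $x$ be a homology class of $P$ of positive degree, with field coefficients, such that $\theta_*x=x$. Then the image of $x$ in $\HH_\bullet(H)$ is decomposable. It is zero if $x$ is primitive.
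\end{lemma}

\begin{proof}
Cut a bounded convex cone by parallel hyperplanes into open slabs $B_0,B_1,\ldots$ converging to its apex, so that $B_{2i}$ and $B_{2i+1}$ have larger volume than $K_i$. By (1), choose $g_{2i},g_{2i+1}\in H$ carrying $K_i$ into $B_{2i}$ and $B_{2i+1}$ respectively. The diameters of the slabs tend to zero. So
$$\Sigma(q)=\prod_{i\geq0}g_{2i}\,\theta^i(q)\,g_{2i}^{-1}$$
defines a homomorphism $\Sigma\colon P\to H$.

By (2), choose $a_i\in H$ supported in the interior of $\overline{B_{2i}\cup B_{2i+1}}$ with $a_ig_{2i}=g_{2i+1}$ on $K_{i+1}$. Likewise choose $b_i$ supported in the interior of $\overline{B_{2i+1}\cup B_{2i+2}}$ with $b_ig_{2i+1}=g_{2i+2}$ on $K_{i+1}$. Then $u=(\prod b_i)\circ(\prod a_i)$ lies in $H$, and
$$\Sigma(q)=g_0qg_0^{-1}\cdot u\,\Sigma(\theta q)\,u^{-1}.$$
The two factors are supported in disjoint convex sets. Hence $\Sigma_*x=x+\Sigma_*\theta_*x$ modulo decomposables, with equality if $x$ is primitive.
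\end{proof}

\subsection{A section of the normal bundle map.}
Halving the transverse measure is an automorphism $T$ of $\Psi$ which commutes with embeddings. So it defines a self-map of $B\G$ over $B\mathrm{STop}(n)$.

\begin{proposition}\label{p:section}
For $n\geq2$, the fibration $B\G\to B\mathrm{STop}(n)$ has a section.
\end{proposition}

\begin{proof}
We claim that $1-T_*$ is bijective on every homotopy group of $X$. On $\pi_n(X)$ it is multiplication by $1/2$. For the higher groups, consider the H-map $D=\mathrm{id}-\Omega^nT$ of $\Omega^n_0X$. This space is simple, so it suffices to show that $D_*$ is bijective on homology with coefficients in any field. Let $\lambda$ be the dilation of $\R^n$ with Jacobian $1/2$. Under scanning, $\Omega^nT$ corresponds to the automorphism $\theta(g)=\lambda g\lambda^{-1}$ of $H$.

Let $x$ be primitive with $D_*x=0$, so that $\theta_*x=x$. Homology commutes with directed unions. So $x$ comes from a primitive $\theta$-invariant class of the subgroup supported in a large cube $K_0$ centered at $0$. Lemma \ref{l:swindle} with $K_i=\lambda^i(K_0)$ gives $x=0$. A map of connected coalgebras which is injective on primitives is injective.

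Now let $x$ be any class of positive degree. After a translation, it comes from the subgroup supported in a cube so far from $0$ that a hyperplane separates the cube from all its images under $\lambda^i$, $i\geq1$. On this subgroup put $\Sigma'(q)=\prod_{i\geq0}\theta^i(q)$. Then $\Sigma'(q)=q\cdot\theta\Sigma'(q)$, so $D_*\Sigma'_*x=x$ modulo decomposables. A map of connected algebras which is onto on indecomposables is onto. This proves the claim.

The space of pairs consisting of $x\in X$ and a path from $x$ to $Tx$ fibers over $X$ with fiber $\Omega X$. The connecting homomorphism is $\pm(1-T_*)$, so this space is weakly contractible. The same construction, performed fiberwise, gives a fibration over $B\mathrm{STop}(n)$ with weakly contractible fibers which maps to $B\G$. It has a section.
\end{proof}

\subsection{Whitehead products.}

\begin{proposition}\label{p:white}
Let $n\geq3$. Then $[\iota_a,\iota_b]=0$ in $\pi_{2n-1}(X)\otimes\Q$ for all $a,b\in\R$.
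\end{proposition}

\begin{proof}
We use rational coefficients. Give
$$U=\R/\Z\times\R^{n-1},\qquad V=S^{n-2}\times\R^2$$
their product measures. Frame them as tubular neighborhoods of a circle and an $(n-2)$-sphere in $\R^n$ with linking number one. On both, let $\lambda$ halve the last coordinate. By Corollary \ref{c:X}, the sections $s_\mu$ over $U$ and $V$ have null-homotopies, and these are unique up to homotopy. So the identifications $\cS(U)\simeq\Map_*(U^+,X)$ and $\cS(V)\simeq\Map_*(V^+,X)$ are canonical up to homotopy.

\emph{A class on $U$.} For $f\in C_c(\R^{n-1})$ let $\phi_f(t,x)=(t+f(x),x)$. Let $P_U$ be generated by these twists and by the maps $g=\mathrm{id}\times g'$, where $g'$ is a compactly supported measure preserving homeomorphism of $\R^{n-1}$. It is a semidirect product with normal subgroup $C_c(\R^{n-1})$. Therefore
$$\theta(\phi_f\,g)=\lambda\,\phi_{4f}\,g\,\lambda^{-1}$$
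is an automorphism of $P_U$.

Let $\ell(s)=\max(1-|s|,0)$, and put $f(x)=a\prod_i\ell(x_i)$ and $f'=f\circ\lambda^{-1}$. We have
$$\ell(s)=\tfrac12\ell(2s+1)+\ell(2s)+\tfrac12\ell(2s-1).$$
Since $n-1\geq2$, a translation of a cube in $\R^{n-1}$ extends to a compactly supported measure preserving homeomorphism. Hence $[\phi_f]=2[\phi_{f'}]$ in $\HH_1(P_U)$, and
$$\theta_*[\phi_f]=4[\phi_{f'}]=2[\phi_f].$$
The isotopy $\phi_{sf}$, $s\in[0,1]$, is a loop in $\Psi_c(U)$ with mass flow $\int f=a$. Since $U^+\simeq S^{n-1}\vee S^n$ and $\pi_{n+1}(X)=0$, we have $\pi_1\cS(U)=\pi_n(X)$. Apply \eqref{e:RS} in a torus containing the support. It shows that the loop scans to
$$S^1\wedge U^+\to S^1\wedge S^{n-1}\xrightarrow{\ \pm\iota_a\ }X,$$
where the first map is induced by the projection $U\to\R^{n-1}$.

\emph{A class on $V$.} Let $P_V$ be the group of compactly supported measure preserving homeomorphisms of $V$, and let $\theta$ act on it as conjugation by $\lambda$. Define $\beta_b\in\pi_{n-2}\cS(V)$ as the composition
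$$S^{n-2}\wedge V^+\to S^{n-2}\wedge S^2\xrightarrow{\ \iota_b\ }X.$$
By Theorem \ref{t:MT}, its Hurewicz image defines a class in $\HH_{n-2}(\Psi_c(V))$. Let $y$ be the image of this class in $\HH_{n-2}(P_V)$. On $\Psi_c(V)$, the automorphism $\theta$ is $T$ followed by transport along $\lambda$. As $\lambda$ is properly isotopic to the identity, $\theta$ acts on $\Map_*(V^+,X)$, up to homotopy, as composition with $T$. It sends $\beta_b$ to $\beta_{b/2}$, and therefore $\theta_*y=y/2$.

\emph{The product.} The class $x=[\phi_f]\times y\in\HH_{n-1}(P_U\times P_V)$ is fixed by $\theta$. Put
$$K_0=\R/\Z\times[-r,r]^{n-1}\ \sqcup\ S^{n-2}\times[-r,r]^2 .$$
Let $P<P_U\times P_V$ be the subgroup for which all the defining functions and homeomorphisms are supported in the corresponding parts of $K_0$. For large $r$, the class $x$ comes from a $\theta$-invariant class of $P$. By (OU), the linked embedding $K_0\subset\R^n$ can be made measure preserving. The sets $K_i=\lambda^i(K_0)$ are admissible, as their cores have codimension at least two. By Lemma \ref{l:swindle}, the image of $x$ in $\HH_{n-1}(\Omega_0^nX)$ is decomposable.

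By construction, this image is the fundamental class pushed forward along
$$S^1\times S^{n-2}\xrightarrow{\ w\ }\Omega_0^n(S^n\vee S^n)\xrightarrow{\ (\pm\iota_a)\vee\iota_b\ }\Omega^n_0X,$$
where $w$ is given by the two projections above. The middle space is rationally $(n-2)$-connected, so its homology in degree $n-1$ is $\pi_{2n-1}(S^n\vee S^n)\otimes\Q$. After retracting onto either sphere, $w$ factors through $S^1$ or through $S^{n-2}$. Hence the class of $w$ is a multiple of the Whitehead product of the two inclusions.

The coefficient is the Hopf invariant, that is, the linking number in $S^1\times S^{n-2}\times\R^n$ of the preimages of a point of each sphere. These preimages are
$$\{*\}\times S^{n-2}\times\mathrm{core}(U)\quad\text{and}\quad S^1\times\{*\}\times\mathrm{core}(V),$$
and they link once. Thus the Hurewicz image of $[\iota_a,\iota_b]\in\pi_{n-1}(\Omega_0^nX)$ is decomposable. But $\HH_\bullet(\Omega^n_0X;\Q)$ is the free graded commutative algebra on the rational homotopy groups. So $[\iota_a,\iota_b]=0$.
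\end{proof}

For an $(n-1)$-connected space, the rational Hurewicz map is injective below degree $2n-1$. In that degree its kernel is spanned by Whitehead products of elements of $\pi_n$. We conclude the following.

\begin{corollary}\label{c:linear}
Let $n\geq3$. There is a map
$$\varkappa\colon X\to \mathbf K=\prod_{i=n}^{2n-1}K(\pi_i(X)\otimes\Q,\,i)$$
which induces an isomorphism on rational homotopy groups in degrees at most $2n-1$.
\end{corollary}

\section{Moving a mass}\label{s:mass}

\subsection{A mass on an arc.}
For a vector bundle $\xi$, let $S^\xi$ be its fiberwise one-point compactification.

\begin{proposition}\label{p:arc}
Let $n\geq3$, let $\eta$ be the universal bundle over $B\mathrm{SO}(n-1)$, and let $\xi=\eta\oplus\R$. There is a fiberwise map $j\colon S^\xi\to X_\xi$ which represents $\iota_1$ on every fiber.
\end{proposition}

\begin{proof}
The topological group $\Lambda=\Diff^1_+(S^{n-2})$ acts on $\R^{n-1}$ by
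$$g\cdot(ru)=r\,J_g(u)^{-1/(n-1)}\,g(u),\qquad r\geq0,\ u\in S^{n-2},$$
where $J_g$ is the Jacobian. This is the usual Maharam extension, written in polar coordinates. It preserves Lebesgue measure, fixes $0$ and extends the linear action of $\mathrm{SO}(n-1)$.

Let $\Lambda$ act on $\R^n=\R^{n-1}\times\R$ through the first factor. It fixes the arc $I=\{0\}\times[0,1]$ pointwise. So it preserves two good measures: Lebesgue measure $\mu_0$, and the sum $\mu_1$ of $\mu_0$ and the length measure of $I$.

Let $\mathbb S$ be the homotopy pushout of $\R^n\leftarrow\R^n\setminus I\to\R^n$. The two measures agree outside $I$. Using one on each copy of $\R^n$, we get a map
$$\mathbb S\hq\Lambda^\delta\to B\G .$$
Its normal bundle is pulled back from the vertical tangent bundle of $\R^n\hq\Lambda$. That space is equivalent to $B\Lambda$ by the inclusion of the origin. So our map is a lift of the composition
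$$\mathbb S\hq\Lambda^\delta\to\mathbb S\hq\Lambda\to B\Lambda\to B\mathrm{STop}(n).$$
By (T) the first arrow is acyclic. As $X$ is simply connected, all obstruction groups vanish, and the lift extends over $\mathbb S\hq\Lambda$.

Over $B\mathrm{SO}(n-1)$, the bundle with fiber $\mathbb S$ is fiber homotopy equivalent to $S^\xi$, and the lift gives $j$. On a fiber, $j$ is the difference of $s_{\mu_1}$ and $s_{\mu_0}$. This is $\iota_1$, because $\mu_1$ has excess one.
\end{proof}

By pulling back, $j$ is defined for every oriented vector bundle of rank $n$ with a nowhere zero section.

\subsection{The Euler obstruction.}
A map $v\colon S^{n-1}\to S^{n-1}$ is a nowhere zero section of the trivial bundle of rank $n$ over $S^{n-1}$. So it yields a map $j_v\colon S^{n-1}\times S^n\to X$. The next lemma deals with the zero of a vector field when $\chi(M)\neq0$. The analogous obstruction for diffeomorphisms is also treated homologically in \cite{Nos}.

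\begin{lemma}\label{l:euler}
If $n$ is even or $\deg v=0$, then $(j_v)_*[S^{n-1}\times S^n]=0$ in $\HH_{2n-1}(X;\Q)$.
\end{lemma}

\begin{proof}
By naturality the class equals $(\deg v)\,\epsilon$, where $\epsilon$ is its value for $v=\mathrm{id}$. We show that $\epsilon=0$ for even $n$.

Let $g\colon S^{n-1}\to \mathrm{SO}(n)$ be the clutching map of $TS^n$. Its last column $v$ has degree $\pm2$. Up to homotopy $j_v(u,x)=g(u)\cdot\iota_1(g(u)^{-1}x)$. Hence $\pm2\epsilon$ is the image of $[S^{n-1}]\times\iota_1$ under the action of $g$ on $X$. In other words, it is the differential of $[S^n]\otimes\iota_1$ in the Serre spectral sequence of $X_{TS^n}\to S^n$.

The group $\mathrm{SL}_2(\Q)$ contains cocompact Fuchsian groups \cite{Tak}. Passing to a finite cover, we get a closed surface $F$ with a flat $\mathrm{SL}_2(\Q)$-bundle $L$ of even non-zero Euler number. Then $L\oplus\R$ is trivial. Let $\zeta$ be the product of $n/2$ copies of $L$ over $Z=F^{n/2}$. By induction $\zeta\oplus\R$ is trivial. So $\zeta=q^*TS^n$ for some $q\colon Z\to S^n$, and $2\deg q=\langle e(\zeta),[Z]\rangle\neq0$.

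The group $\Q^n\rtimes\pi_1(Z)$ acts on $\R^n$ by volume preserving affine maps. The resulting map from its classifying space to $B\G$ has normal bundle pulled back from $\zeta$. We obtain a map of fibrations
$$B(\Q^n\rtimes\pi_1(Z))\to X_{TS^n}$$
covering $q$. The module $\HH_n(\Q^n;\Q)$ is trivial and is spanned by the class of $\R^n/\Z^n$. This class maps to $\iota_1$, since the torus has volume one. The rational homology of $\Q^n$ vanishes above degree $n$, so all differentials vanish on $[Z]\otimes[\R^n/\Z^n]$. They therefore vanish on its image $(\deg q)[S^n]\otimes\iota_1$.
\end{proof}

\section{Proofs of the theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:flow}]
The case $k=0$ is clear. Rescaling identifies the components of $\Psi(M)$ and multiplies $\av$ by a positive constant. So it suffices to produce cycles in any component.

Let $N$ be $M$ with the center of a disc removed. Identify the punctured disc with $A=S^{n-1}\times(0,\infty)$ by $(u,t)\mapsto e^{-t}u$. Give $N$ a Riemannian metric which is a product on $A$, and let $\mu$ be its measure. Choose a nowhere zero vector field on $N$. If $n$ is odd, take one that extends to a nowhere zero field on $M$.

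Proposition \ref{p:arc} gives $j\colon S^{TN}\to X_{TN}$. The manifold $N$ has the homotopy type of an $(n-1)$-complex, so all sections of $X_{TN}$ are homotopic. We may thus assume that $j$ sends the section at infinity to $s_\mu$. For small $\varepsilon$, define $\sigma\colon N\to\cS(N)$ by
$$\sigma(z)(x)=j_x\Big(\frac{\exp_x^{-1}(z)}{\varepsilon-d(x,z)}\Big)\quad\text{if } d(x,z)<\varepsilon,$$
and $\sigma(z)(x)=s_\mu(x)$ otherwise. Since $j$ represents $\iota_1$ on fibers, the difference class $\ev^*\Theta-s_\mu^*\Theta$ pulls back, up to sign, to the Thom class of the diagonal in $N\times N$.

\emph{Degrees $0<k<n$.} Let $a\in\HH_k(N)=\HH_k(M)$. By Theorem \ref{t:MT}, the class $\sigma_*a$ is represented by a cycle in $\Psi_c(N)$. Cut the end off beyond all the supports involved, and attach a disc with a good measure. We get a cycle $z$ in $\Psi(M)$, and $\av(z)=\pm a$ by \eqref{e:RS}.

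\emph{Degree $n$.} Let $N_1=N\setminus\{t>1\}$. Then $\sigma$ maps $(N_1,\partial N_1)$ to $(\cS(N),\cS(A))$. Put
$$y=\sigma_*[\partial N_1]\in\HH_{n-1}(\cS(A);\Q).$$
Let $\tau\colon A\to A$ be the shift $t\mapsto t+1$. For $r\geq2$, let $A_r\cong\R^n$ be $S^{n-1}\times(-\infty,r]$, with the product measure, together with a fixed disc of finite good measure attached at $t=r$. We claim that
\begin{enumerate}
\item[(i)] $\tau_*y=y$;
\item[(ii)] the sphere $\sigma|_{\partial N_1}$ is rationally null-homologous in $\cS(A_r)$.
\end{enumerate}

Frame $A$ by the fields $|x|\,\partial/\partial x_i$ of the disc. This framing is $\tau$-invariant, and its part over $t<r$ extends over $A_r$. Realize $\mathbf K$ in Corollary \ref{c:linear} as a topological abelian group. For $O=A$ or $O=A_r$, the formula $s\mapsto\varkappa s-\varkappa s_\mu$ defines a map
$$\cS(O)\to\Map_*(O^+,\mathbf K).$$
It is bijective on components. The fiber of $\varkappa$ is rationally $(2n-1)$-connected and $\dim O=n$. So by (M) the map is an isomorphism on $\HH_{n-1}(\,\cdot\,;\Q)$.

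For $O=A$ the map commutes with $\tau$. The embedding $\tau$ is isotopic to the identity, so it acts trivially on the homology of the target. This proves (i).

For $O=A_r$, our sphere determines an element of $\pi_{n-1}(\Omega^n\mathbf K)=\pi_{2n-1}(X)\otimes\Q$. This element is the value of the last coordinate of $\varkappa$ on the difference cycle of the two maps $(z,x)\mapsto\sigma(z)(x)$ and $(z,x)\mapsto s_\mu(x)$ on $\partial N_1\times A$. Both maps factor through $j$. So the difference cycle is the image of a class in $\HH_{2n-1}(S^{TA})=\HH_{2n-1}(S^{n-1}\times S^n)$. It vanishes by Lemma \ref{l:euler}; for odd $n$ the vector field has degree zero on $\partial N_1$. This proves (ii).

We now pass to rational chains of families, using Theorem \ref{t:MT} for $N$, $A$ and $A_r$. The null-homology in (ii) may occupy a long piece of the cylinder, and (i) lets us make room for it.

By the five lemma, $\sigma_*[N_1,\partial N_1]$ is represented by a chain $c$ in $\Psi_c(N)$ whose boundary $\bar y$ lies in $\Psi_c(A)$. By (i) there is a chain $b_1$ in $\Psi_c(A)$ with $\partial b_1=\tau\bar y-\bar y$. Take $r$ so large that $c$, $b_1$ and a homology from $\bar y$ to $\sigma|_{\partial N_1}$ are supported outside $\{t\geq r\}$. By (ii) there is a chain $b_2$ in $\Psi_c(A_r)$ with $\partial b_2=\bar y$. It is supported outside $\{t\leq-m\}$ for some positive integer $m$. All these chains can be taken to have the same excess.

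Cut $N$ at $t=r+m$ and attach the fixed disc. The result is $M$ with a finite good measure, and $\tau^m$ embeds $A_r\setminus\{t\leq -m\}$ in it, preserving the measure. The chain
$$z=c+\sum_{i=0}^{m-1}\tau^ib_1-\tau^mb_2$$
is a cycle in $\Psi(M)$. Let $x$ be a point of $N$ outside the closure of $A$. By \eqref{e:RS},
$$\av(z)=\pm\langle\ev_x^*\Theta,z\rangle\,[M].$$
The evaluation $\ev_x$ is constant on every term of $z$ except $c$. On $c$ it represents the class of $\ev_x\circ\sigma\colon N_1/\partial N_1\to X$, which is $\pm\iota_1$. Hence $\av(z)=\pm[M]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gamma}]
By Theorem \ref{t:flow} there is a class $z$ with $\langle c_M,\av(z)\rangle\neq0$. Then $\Gamma(c)\neq0$ by \eqref{e:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:char}]
Let $N$ be the interior of $W$, with a good measure $\mu$ of infinite mass. The group $\cH$ is weakly equivalent to $\Homeo(W,\partial W)^{\rm top}$. Take homotopy quotients in Theorem \ref{t:MT}. By \eqref{e:quot} we get a homology equivalence
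$$\mathcal M\hq\cH^\delta\to\cS(N)\hq\cH$$
over $B\cH$. The source is a disjoint union of classifying spaces of the discrete groups $\Homeo_c(N,m)$, $m\in\mathcal M$. The target classifies $N$-bundles, trivialized near the ends, together with a lift of the vertical tangent bundle to $B\G$ which equals $s_\mu$ near the ends.

A homology class of $B\cH$ is carried by a bundle over a finite complex. Proposition \ref{p:section} lifts its vertical tangent bundle to $B\G$. On a collar of the ends, this lift does not depend on the point of the base. There it is homotopic to $s_\mu$, since $\dim\partial W=n-1$ and $X$ is $(n-1)$-connected. By homotopy extension, the bundle defines a map to $\cS(N)\hq\cH$.

The given class is therefore a sum of classes coming from groups $\Homeo_c(N,m)$. Each summand comes from the subgroup supported in the interior of some $W'\subset N$, where $W'$ is $W$ with an open collar removed. By (OU), a homeomorphism $W'\to W$ isotopic to the inclusion carries $m$ to a multiple of $\omega$. So each summand comes from $\Homeo_c(W,\omega)$.
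\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mmm}]
Let $W$ be $S$ with an open disc removed. The components of $\Homeo(W,\partial W)^{\rm top}$ are contractible, so its classifying space is that of the mapping class group of $W$. In a given degree and for large $g$, the monomials in the $\kappa_i$ are linearly independent on this group \cite{Har,Mil,Mor}. By Theorem \ref{t:char} they remain independent on $\Homeo_c(W,\omega)$, which is a subgroup of $\Homeo_+(S,\omega)$.
\end{proof}

\section{Products}\label{s:products}

In odd dimensions the same construction detects products of classes.

\begin{proposition}
Let $M$ be aspherical of odd dimension $n\geq3$, and suppose $\pi_1(M)$ has trivial center. Let $c_1,\ldots,c_l$ be a homogeneous basis of $\bigoplus_{0<k<n}\HH^k(M)$. Then the classes $\Gamma(c_i)$ freely generate a graded commutative subalgebra of $\HH^\bullet(\Homeo_0(M,\omega))$.
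\end{proposition}

\begin{proof}
Let $N$ and $j$ be as in the proof of Theorem \ref{t:flow}. On $\cS(N)$ consider the classes
$$x_i=\int_N c_i\cup(\ev^*\Theta-s_\mu^*\Theta).$$
Pull them back along $j$ to a component of the space of compactly supported sections of $S^{TN}$. As $n$ is odd, the Thom class $S^{TN}\to K(\Q,n)$ is a rational equivalence on fibers. By (M), this component is rationally equivalent to a component of $\Map_*(N^+,K(\Q,n))$. The latter is a product of Eilenberg--MacLane spaces whose cohomology is freely generated by the $x_i$.

Let $f\neq0$ be a graded commutative polynomial of a fixed cohomological degree. Write $f=\sum f_w$, where $f_w$ consists of the monomials with $w$ factors. By Theorem \ref{t:MT}, some cycle $z$ in $\Psi_c(N)$ pairs non-trivially with some $f_w(x_1,\ldots,x_l)$. Close up the end so that the total mass is $v\,\omega(M)$, and rescale. Here $v$ can be any large number. By \eqref{e:gamma} and \eqref{e:RS}, after adjusting the signs of the $x_i$, the value of $f(\Gamma(c_1),\ldots,\Gamma(c_l))$ on the resulting cycle is
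$$\sum_w v^{-w}\langle f_w(x_1,\ldots,x_l),z\rangle .$$
It is non-zero for all but finitely many $v$.
\end{proof}

Our results bound the homology of these groups from below and do not compute it. By Theorem \ref{t:MT}, the group $H$ is acyclic if and only if $X$ is a $K(\R,n)$. Propositions \ref{p:section} and \ref{p:white} are consistent with this for $n\geq3$, but we do not know whether it holds. We have also not proved Theorem \ref{t:MT} or Theorem \ref{t:char} for closed manifolds.

\end{document}
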